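\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\def\TT{\mathbb T^3}
\def\D{\mathscr D}\def\N{\mathscr N}\def\K{\mathscr K}
\def\J{\mathscr J}\def\G{\mathscr G}\def\ep{\varepsilon}
\def\step#1#2{\par\medskip\noindent{\it #1 step:} #2\par\noindent}

\title{Weak solutions of the three-dimensional compressible Navier--Stokes equations for $1\le\gamma<9/8$, with vacuum, jumps and arbitrary kinetic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct weak solutions of the barotropic Navier--Stokes equations on the three-dimensional torus, on any finite time interval, for every adiabatic exponent $1\le\gamma<9/8$. This range contains the isothermal gas and lies below the one reached by compactness methods. The initial density is any bounded upper semicontinuous function, possibly vanishing, and the initial velocity only has finite kinetic energy. The solutions are renormalized and belong to the energy class. They satisfy the energy equality after an initial excess of energy, which is positive but arbitrarily small. We first show that a nonnegative stress of small mass, acting on the gas as a feedback, prevents singularities. We then replace this stress by the motion of small dense portions of the gas.
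\end{abstract}

\section{Introduction}
We consider, in $(0,T)\times\TT$ with $T<\infty$ arbitrary, the Cauchy problem
\begin{equation}\label{NS}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p(\rho)=Lu,\qquad
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{equation}
Here $p(\rho)=\rho^\gamma$ and $Lu=\mu\Delta u+\nu\nabla\dv u$ with $\mu>0$, $\nu\ge0$, which covers all physical constant viscosities. The energy and the dissipation are
\[
E(t):=\int\Big(\frac12\rho|u|^2+H(\rho)\Big)dx,\qquad
\D(u):=\int\big(\mu|\nabla u|^2+\nu(\dv u)^2\big)\,dx,
\]
where $H(\rho)=\rho^\gamma/(\gamma-1)$ if $\gamma>1$, and $H(\rho)=\rho\log\rho-\rho+1$ if $\gamma=1$.

Weak solutions for large data were obtained by Lions \cite{Lio} for $\gamma\ge9/5$, and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. For smaller exponents the energy bound no longer prevents $\rho|u|^2$ from concentrating (see Hu \cite{Hu}). Jiang and Zhang \cite{JZ} treated $\gamma>1$ under spherical symmetry, and Plotnikov and Weigant \cite{PW} treated $\gamma=1$ in dimension two. In dimension three without symmetry, Hong, Peng and Zhu \cite{HPZ} recently reached $\gamma>4/3$ on the torus, and Liu and Zhang \cite{LZ} reached $\gamma>9/8$ in the whole space. In another direction, the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS} was extended to viscous fluids by Buckmaster and Vicol \cite{BV}, and to the energy class of some power-law fluids in \cite{BMS}. Non-uniqueness for compressible viscous flows was obtained in \cite{LQZZ} with a weakened viscosity, and in the preprints \cite{P1,P2} with the classical one, from the rest state or from data produced by the construction.

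We solve \eqref{NS} for $1\le\gamma<9/8$ and prescribed large data, which may contain vacuum and discontinuities (see Theorem~\ref{thm}). The solutions have finite energy in the sense of \cite{FNP}. They satisfy the integrated energy inequality with $E_0+\ep$ in place of the initial energy $E_0$, for any given $\ep>0$. We do not reach $\ep=0$ (see Remark~\ref{limits}).

The proof has two parts. In the first one (see Lemma~\ref{control}) we add to the dissipation potential a small multiple of the largest rate of compression. This amounts to a nonnegative stress whose mass is small at every time. Hoff's multiplier \cite{Hof}, combined with Schur's inequality, then yields global regularity. This estimate may be compared with the two-sided blow-up criterion of \cite{HLX}. In the second part (see Lemma~\ref{pert}) the stress is focused on one small ball at a time, where fast dense particles take it over. The momentum exchanged during the focusing is stored in heavier particles. The exponent $9/8$ is the threshold below which the focused stress can confine the fast particles.

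The duality between nonnegative stresses and monotone fields, used in both parts, is due to Cavalletti and Westdickenberg \cite{CW} (see also \cite{CSW,Ser}). Subsolutions with a positive stress were used for inviscid gases in \cite{CVY}. The idea of a concentrated block which sweeps the domain comes from Bru\`e, Colombo and Kumar \cite{BCK}.

\subsection*{Notations}
\begin{itemize}
\item $\TT=\mathbb R^3/\mathbb Z^3$. The norm of $L^q(\TT)$ is $\|\cdot\|_q$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing.
\item $(\nabla u)_{ij}=\partial_ju_i$, $Du$ is the symmetric part of $\nabla u$, and $\dot g=\partial_tg+u\cdot\nabla g$.
\item $K(u)\in[0,\infty]$ is the least $k\ge0$ such that $Du\ge-kI$, that is, such that $u+kx$ is monotone.
\item A rigid motion is an affine field with skew-symmetric gradient.
\item $aB$ is the ball with the same center as $B$ and $a$ times its radius.
\item $n_1,\dots,n_4$ are the vertices of a regular tetrahedron inscribed in the unit sphere.
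\end{itemize}

\begin{definition}\label{weak}
A weak solution of \eqref{NS} is a pair with $0\le\rho\in C([0,T];L^\gamma)$, $u\in L^2(0,T;H^1)$ and $E\in L^\infty(0,T)$, which satisfies \eqref{NS}, initial conditions included, in the sense of distributions, as well as
\[
\partial_tb(\rho)+\dv\big(b(\rho)u\big)+\big(\rho b'(\rho)-b(\rho)\big)\dv u=0
\]
for every $b\in C^1([0,\infty))$ with $b'$ of compact support. Following \cite{FNP}, it is a finite energy weak solution if moreover $E'+\D(u)\le0$ in the sense of distributions on $(0,T)$.
\end{definition}

\section{Statement of the results and examples}
\subsection{The main results}
Assume that
\begin{equation}\label{data}
\rho_0\ge0\ \hbox{ is bounded and upper semicontinuous},\qquad \int\rho_0>0,\qquad\int\rho_0|u_0|^2<\infty,
\end{equation}
and denote by $E_0$ the energy of these data.

\begin{theorem}\label{thm}
Let $1\le\gamma<9/8$ and assume \eqref{data}. For every $e\in C([0,T])$ with $\min e>E_0$, problem \eqref{NS} has a weak solution such that
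\begin{equation}\label{balance}
E(t)+\int_0^t\D(u)\,ds=e(t)\quad\hbox{for a.e. }t\in(0,T).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Under the same assumptions, for every $\ep>0$ there are infinitely many finite energy weak solutions satisfying $E(t)+\int_0^t\D(u)\le E_0+\ep$ for a.e.\ $t$.
\end{corollary}

\begin{remark}\label{limits}
We prove nothing for $\ep=0$, for $\gamma=9/8$, or for initial densities of finite energy which do not satisfy \eqref{data}. Because of the excess of energy, our solutions do not coincide with the local classical solution when the data are smooth.
\end{remark}

\subsection{Auxiliary lemmas}
For a force $f\in L^1(\TT)^3$, set
\[
\N(f):=\sup_{\Phi\in\K}\,-\langle f,\Phi\rangle,\qquad
\K:=\Big\{\Phi\in C^\infty(\TT)^3:\ K(\Phi)\le1,\ \int\Phi=0\Big\}.
\]
The data and the function $e$ are fixed from now on.

\begin{definition}\label{sub}
A subsolution is a triple $(\rho,u,\bar p)$ with the following properties.
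\begin{itemize}
\item $u$ and $\bar p$ are smooth in $(0,T]\times\TT$, and $u\in L^2(0,T;H^1)$.
\item $\rho$ is a bounded solution of the continuity equation with datum $\rho_0$. In $(0,T]\times\TT$ it is upper semicontinuous and satisfies $p(\rho)<\bar p$.
\item $\rho u(t)\to\rho_0u_0$ in $L^1$ as $t\to0$, and $f:=\rho\dot u-Lu+\nabla\bar p$ has zero mean.
\item With $d(t):=2\big(e(t)-E(t)-\int_0^t\D(u)\big)$ and $G(t):=\int(\bar p-p(\rho))$, we have
\begin{equation}\label{strict}
\inf_{(0,T]}\big(d-\N(f)-3G\big)>0.
\end{equation}
\end{itemize}
\end{definition}

\begin{remark}\label{gal}
The mean of $f$ can be removed by a change of frame. Let $y''=-\int f/\int\rho_0$, $y(0)=y'(0)=0$. Translate the triple by $y(t)$ and add $y'(t)$ to the velocity. Then $f$ is replaced by a translate of $f+\rho y''$, and $\|\rho y''\|_1=|\int f|$.
\end{remark}

Theorem~\ref{thm} follows from the next two lemmas.

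\begin{lemma}\label{exist}
There exists a subsolution.
\end{lemma}

\begin{lemma}\label{pert}
Let $1\le\gamma<9/8$. There is $c_\gamma\in(0,1)$ such that, for every subsolution and every $\eta>0$, there is a subsolution $(\rho',u',\bar p')$ with $\int_0^Td'\le(1-c_\gamma)\int_0^Td$ and
\[
\|u'-u\|_{L^2(H^1)}+\sup_t\big(\|\rho'-\rho\|_\gamma+\|H(\rho')-H(\rho)\|_1+\|\rho'u'-\rho u\|_1\big)\le\eta,
\]
\[
\int_0^T\|\rho'u'\otimes u'-\rho u\otimes u\|_1\,dt\le\int_0^Td\,dt+\eta.
\]
\end{lemma}

Lemma~\ref{exist} relies on a controlled system, in which the pressure is computed from a regular majorant of the density. Let $v\in L^2(0,T;H^1)$ be continuous for $t>0$, with $K(v)$ and $\|v\|_\infty$ in $L^1(0,T)$. Its backward flow $Y_t$, from time $t$ to time $0$, is Lipschitz with constant $\exp\int_0^tK(v)$. Let $\rho[v]$ be the bounded solution of the continuity equation with datum $\rho_0$. Given $t_1\in(0,T)$ and a smooth $\sigma_0>0$, let $\sigma[v]$ equal $\sigma_0\circ Y_t$ for $t\le t_1$, and solve the continuity equation for $t\ge t_1$. Since $\dv v\ge-3K(v)$,
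\begin{equation}\label{comp}
\sigma_0\ge e^{\eta}\rho_0\quad\hbox{and}\quad3\int_0^{t_1}K(v)<\eta
\qquad\Longrightarrow\qquad\rho[v]\le\sigma[v].
\end{equation}

\begin{lemma}\label{control}
Let $\ep\in(0,1)$. There exist $t_1,\sigma_0,\eta$ and a field $u$ as above, satisfying the hypothesis of \eqref{comp}, such that the following holds with $\rho=\rho[u]$ and $\sigma=\sigma[u]$.
\begin{itemize}
\item[(i)] $\|u\|_{H^2}+\|\partial_tu\|_2+\|\sigma\|_{H^1}$ is bounded on $(s,T)$ for each $s>0$.
\item[(ii)] $\rho u(t)\to\rho_0u_0$ in $L^1$ as $t\to0$, $E(t)+\int_0^t\D(u)\le E_0+\ep$, and $\int(p(\sigma)-p(\rho))\le\ep$.
\item[(iii)] The force $f=\rho\dot u-Lu+\nabla p(\sigma)$ satisfies $\N(f)+|\int f|\le5\ep$ for a.e.\ $t$.
\end{itemize}
\end{lemma}

All these lemmas use the following properties of monotone fields. For a ball $B$ of radius $\ell$, put
\[
o_B(\Psi):=\frac1\ell\,\inf_{r\ \rm rigid}\ \sup_{B/4}|\Psi-r|.
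\]

\begin{lemma}\label{mono}
There are absolute constants $c,C>0$ with the following properties.
\begin{itemize}
\item[(i)] The oscillation of a periodic field $u$ is at most $CK(u)$. The set $\K$ is bounded in $L^\infty$ and precompact in $L^2$. In particular $\N(f)\le C\|f\|_1$.
\item[(ii)] If $f\in L^1$ has zero mean, there is a measure $R$, with values in the nonnegative symmetric matrices, such that $f+\dv R=0$ and $\int\tr R=\N(f)$.
\item[(iii)] Let $B=B(z,\ell)$ and let $\Psi$ be smooth and monotone in $2B$. If $|y_i-z-\ell n_i|\le\ell/100$ and $\bar y$ is the mean of the $y_i$, then
\[
c\,o_B(\Psi)\le\frac1{\ell^2}\sum_{i=1}^4(y_i-\bar y)\cdot\Psi(y_i)\le C\fint_{2B}\dv\Psi.
\]
\end{itemize}
\end{lemma}

\subsection{Examples}
\subsubsection*{Example 1}
Theorem~\ref{thm} applies to the isothermal gas $p(\rho)=\rho$, with any continuous density $\rho_0\ge0$, $\rho_0\not\equiv0$, and any $u_0\in L^2$. No compatibility condition is needed on the vacuum set.
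\subsubsection*{Example 2}
One may take for $\rho_0$ the characteristic function of any compact set of positive measure. One may also take any Riemann integrable density of positive mass, since it agrees a.e.\ with its upper semicontinuous envelope.

\section{Proof of the results}
\subsection{Proof of the main results}
\noindent{\bf Proof of Theorem~\ref{thm}.}
Start from Lemma~\ref{exist} and apply Lemma~\ref{pert} repeatedly, with $\eta=2^{-k}$. The integrals $\int_0^Td_k$ decay geometrically. Hence $u_k\to u$ in $L^2(H^1)$ and $\rho_k\to\rho$ in $C([0,T];L^\gamma)$. The sequences $H(\rho_k)$, $\rho_ku_k$ and $\rho_ku_k\otimes u_k$ converge in $L^1((0,T)\times\TT)$, and a.e.\ convergence of a subsequence identifies their limits.

The $k$-th subsolution satisfies the momentum equation, with its initial condition, up to the force $f_k-\nabla(\bar p_k-p(\rho_k))$. By \eqref{strict}, the action of this force on a test field $\Phi$ is at most $Cd_k(t)\|\nabla\Phi\|_\infty$, so it disappears in the limit. The renormalized equation passes to the limit by strong convergence. Finally $d_k\to0$ in $L^1(0,T)$ is \eqref{balance}, which also gives $E\in L^\infty$.\qed

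\medskip\noindent{\bf Proof of Corollary~\ref{cor}.}
Take for $e$ any constant in $(E_0,E_0+\ep]$.\qed

\subsection{Proof of the lemmas}
We use three classical results.
\begin{itemize}
\item On a ball, $\inf_{r\ \rm rigid}\|\Psi-r\|_{L^1}\le C\|D\Psi\|_{L^1}$, and a family with $\|\Psi\|_{L^1}+\|D\Psi\|_{L^1}$ bounded is precompact in $L^1$ (\cite{Tem}, Chapter~II).
\item Let $\G$ be convex, proper and lower semicontinuous on $L^2$. If $u\in H^1(0,T;L^2)$, $g\in L^2(0,T;L^2)$ and $g\in\partial\G(u)$ a.e., then $\G(u)$ is absolutely continuous, with derivative $\langle g,\partial_tu\rangle$ (\cite{Bre}, Lemme~3.3).
\item Bounded solutions of a transport equation with velocity in $L^1(W^{1,1})$ and integrable source obey the chain rule (\cite{DL}, Section~II).
\end{itemize}
By the last result $\rho[v]$ is unique, is renormalized, and satisfies $(\int\rho\log\rho)'=-\int\rho\dv v$. By this identity and strict convexity, $\rho[v]$ depends continuously in $C([0,T];L^2)$ on $v\in L^2(H^1)$, as long as $\int K(v)$ stays bounded. Moreover, differentiating the equation of $\sigma=\sigma[v]$ in $x$ gives
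\begin{equation}\label{dsig}
\|\nabla\sigma\|_\infty\le e^{\int K(v)}\|\nabla\sigma_0\|_\infty\ \ (t\le t_1),\qquad
\frac d{dt}\|\nabla\sigma\|_2\le CK(v)\|\nabla\sigma\|_2+C\|\sigma\|_\infty\|\nabla^2v\|_2\ \ (t>t_1).
\end{equation}

\medskip\noindent{\bf Proof of Lemma~\ref{mono}.}
(i) Let $x,y$ lie in the unit cube and let $\zeta=x-y\pm10e_i$. Periodicity gives $(u(x)-u(y))\cdot\zeta\ge-CK(u)$. The convex hull of these six vectors contains the unit ball, whence the oscillation bound. For $\Phi\in\K$ we have $|D\Phi+I|\le\dv\Phi+3$, so $D\Phi$ is bounded in $L^1$. This gives compactness.

(ii) The linear form $D\Phi+kI\mapsto\langle f,\Phi\rangle+k\N(f)$ is defined on a space of continuous symmetric tensors which contains $I$, and it is nonnegative on the nonnegative ones. M.~Riesz's extension theorem provides $R$.

(iii) Take $\ell=1$. The middle term equals
\[
S=\frac14\sum_{i<j}(y_i-y_j)\cdot(\Psi(y_i)-\Psi(y_j)),
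\]
a sum of nonnegative numbers. A tetrahedron is infinitesimally rigid, so after subtracting a rigid motion we have $|\Psi(y_i)|\le CS$. For $y\in B/4$, monotonicity gives $\Psi(y)\cdot(y_i-y)\le CS$. The convex hull of the $y_i-y$ contains a fixed ball centered at $0$, so $|\Psi(y)|\le CS$.

For the second inequality, use $|D\Psi|\le\dv\Psi$ and subtract a rigid motion so that $\|\Psi\|_{L^1(2B)}\le C\int_{2B}\dv\Psi$. Then integrate $\Psi(y_i)\cdot(x-y_i)\le\Psi(x)\cdot(x-y_i)$ over the ball of radius $1/8$ centered at $y_i+\Psi(y_i)/(4|\Psi(y_i)|)$.\qed

\bigskip\noindent{\bf Proof of Lemma~\ref{control}.}
The proof is divided into five steps. We choose successively $\sigma_0\le3\sup\rho_0+1$, the time $t_1$, a number $\Lambda_0\ge1$, and a smooth nondecreasing function $\kappa(t)$ such that
\[
\kappa(0)=0<\kappa(t)\le1\ \ (t>0),\qquad \kappa'^2\le\kappa,\qquad|\kappa''|\le1.
\]
Such a $\kappa$ can be taken below any given positive continuous function on $(0,T]$. We write $P=p(\sigma)$ and $K=K(u)$.

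\step{First}{The controlled system and its approximation.}
Let $\psi_\Lambda(s):=\nu\int_0^s\min(r,\Lambda)\,dr$, and define
\[
\J(u):=\ep K(u)+\max_{\Lambda\ge\Lambda_0}\Big\{\int\psi_\Lambda(\dv u)-\ep(\Lambda-\Lambda_0)\Big\},\qquad
\G(u):=\frac\mu2\|\nabla u\|_2^2+\J(u).
\]
These functionals are nonnegative, convex and translation invariant, and $\G$ is lower semicontinuous on $L^2$. The maximum is attained only at the least $\Lambda\ge\Lambda_0$ for which $q:=\nu(\dv u-\Lambda)_+$ satisfies $\int q\le\ep$. Hence $\Lambda\le\Lambda_0+\nu\|\dv u\|_2^2/\ep$, and the maximum has the G\^ateaux derivative $-\nabla\psi_\Lambda'(\dv u)$. So for $u\in H^2$, every $g\in\partial\G(u)$ has the form
\begin{equation}\label{g}
g=-Lu+\nabla q+\xi,\qquad\langle\xi,v\rangle\le\ep K(v)\ \ \forall v\in H^1,\qquad\langle\xi,u\rangle=\ep K(u).
\end{equation}
We shall solve
\begin{equation}\label{sys}
\rho\dot u+\partial_t(\kappa u)+\nabla P+g=0,\qquad g\in\partial\G(u),\qquad\rho=\rho[u],\quad\sigma=\sigma[u].
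\end{equation}

Let $V_m$ be the space of trigonometric fields of degree at most $m$. Mollify $\J$ on $V_m$ with a radial kernel. We get smooth, convex, translation invariant functions $\J_m\ge\J$, such that $\J_m(v)\to\J(v)$ for each trigonometric $v$. Choose trigonometric fields $u_{0n}\to u_0$ in $L^2(\rho_0dx)$, and numbers $\delta_n\in(0,1)$ with $\delta_n(1+\|u_{0n}\|_2^2)\to0$. Consider the Galerkin projection of \eqref{sys} on $V_m$, with $\J_m$ for $\J$, $\kappa_n:=\kappa+\delta_n$ for $\kappa$, and datum $u_{0n}$. It is locally solvable by the usual fixed point argument.

Test it with $u$. The pressure $P$ is bounded for $t\le t_1$, and $\int P\dv u=-(\int H(\sigma))'$ for $t>t_1$. Therefore
\begin{equation}\label{en}
\sup_t\int(\rho+\kappa_n)|u|^2+\int_0^T\big(\|\nabla u\|_2^2+\J_m(u)\big)\,dt\le C,
\end{equation}
and the solution exists on $[0,T]$. It follows that $\int K\le C/\ep$ and $\rho,\sigma\le M$, where $M$ depends on $\ep$ but not on $\sigma_0,t_1,\Lambda_0,\kappa$. As the mass is positive,
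\begin{equation}\label{sup}
\|u\|_\infty\le C(1+K),\qquad\|v\|_{H^1}\le C\big(\|\sqrt\rho\,v\|_2+\|\nabla v\|_2\big).
\end{equation}
Next, test with $u-\bar u$ for a trigonometric $\bar u$, and use the convexity of $\J_m$. For $t\le t_1$ and $m$ large we get
\begin{equation}\label{start}
\frac12\int\rho|u-\bar u|^2+\ep\int_0^tK\le\frac12\int\rho_0|u_0-\bar u|^2+C(\bar u)\,t+o(1)\qquad(n\to\infty),
\end{equation}
with $C(\bar u)$ independent of $\sigma_0,t_1,\Lambda_0,\kappa$.

Since $\rho_0$ is upper semicontinuous, there are $\eta>0$ and a smooth positive $\sigma_0\ge e^\eta\rho_0$ with $\int(\sigma_0-\rho_0)$ as small as we wish. Choosing $\bar u$ and then $t_1$ in \eqref{start}, we ensure $3\int_0^{t_1}K\le\eta/2$. Also $|\int\sigma(t)-\int\sigma_0|\le C\sqrt{t_1}$ for all $t$. By \eqref{comp}, we can thus fix $\sigma_0$ and $t_1$ so that, for large $n$,
\begin{equation}\label{gap}
\rho\le\sigma,\qquad\int(P-p(\rho))\le\ep,\qquad\int_0^T\!\!\int(P-p(\rho))\,|\dv u|\le\ep/3.
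\end{equation}

\step{Second}{Estimates in terms of $\int\|u\|_\infty^2dt$.}
Put $U:=1+\|\sqrt{\rho+\kappa_n}\,u_t\|_2$. By translation invariance,
\[
\langle\J_m'(u),-\Delta u\rangle=\sum_i\langle\J_m''(u)\partial_iu,\partial_iu\rangle\ge0.
\]
Thus testing with $-\Delta u$ yields
\begin{equation}\label{H2}
\|\nabla^2u\|_2\le C\big(U+\|u\|_\infty\|\nabla u\|_2+\|u\|_2+\|\nabla\sigma\|_2\big).
\end{equation}
Now test with $u_t$, write $\int P\dv u_t=(\int P\dv u)'-\int P_t\dv u$, and use $|P_t|\le C(|u||\nabla\sigma|+|\nabla u|)$. Let
\[
Z:=\frac\mu2\|\nabla u\|_2^2+\J_m(u)-\int P\dv u+C_1,
\]
where $C_1$ is so large that $Z$ is comparable with $1+\|\nabla u\|_2^2+\J_m(u)$. We obtain
\[
Z'+\tfrac14U^2\le C(1+\|u\|_\infty^2)Z+C\|\nabla\sigma\|_2^2.
\]
Combine this with \eqref{dsig}, \eqref{H2} and Gronwall's lemma. For $0\le s\le t_1$ and $t>s$, it follows that
\begin{equation}\label{cond}
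\sup_{[s,t]}\big(Z+\|\nabla\sigma\|_2\big)+\int_s^t\big(U^2+\|u\|_{H^2}^2\big)\quad
\hbox{is bounded in terms of }Z(s)\hbox{ and }\int_s^t\|u\|_\infty^2,
\end{equation}
uniformly in $m,n,\kappa$.

On such an interval, \eqref{H2} and $\|u\|_\infty^2\le C\|u\|_{H^1}\|u\|_{H^2}$ give $\|u\|_{H^2}+\|u\|_\infty^2\le CU$. Differentiate the equation in time, test with $u_t$, and use $\rho_t=-\dv(\rho u)$ and $\J_m''\ge0$:
\begin{align*}
\frac12\frac d{dt}\int(\rho+\kappa_n)|u_t|^2+\mu\|\nabla u_t\|_2^2
&\le-\int\rho u\cdot\nabla\big(|u_t|^2+(u\cdot\nabla u)\cdot u_t\big)-\int\rho(u_t\cdot\nabla u)\cdot u_t\\
&\quad+\int P_t\dv u_t-\kappa''\int u\cdot u_t\\
&\le CU^{3/2}\|\nabla u_t\|_2+CU^3.
\end{align*}
Since $\int_s^tU^2$ is bounded, the uniform Gronwall lemma shows that
\begin{equation}\label{second}
U+\|u\|_{H^2}\ \hbox{ is bounded on }[s',t]\ \hbox{ for each }s'>s,\hbox{ in the same terms.}
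\end{equation}

\step{Third}{The bound on $\|u\|_\infty$.}
Fix $n$. Suppose that, as $m\to\infty$, the quantities in \eqref{cond} stay bounded on an interval starting at $0$. As $\kappa_n\ge\delta_n$, a subsequence converges there in $L^2(L^\infty)\cap L^2(H^1)$. The limit solves \eqref{sys} with $\kappa_n$, and $u_t,\nabla^2u,g\in L^2(L^2)$. Indeed, the subgradient inequality passes to the limit for trigonometric competitors, and extends to all competitors by Fej\'er means. Define $Z$ for this limit, with $\J$ in place of $\J_m$. We claim that
\begin{equation}\label{key}
\langle g,u\cdot\nabla u\rangle\ge-C(K+\Lambda)\|\nabla u\|_2^2-\ep K^2.
\end{equation}
We treat separately the three terms of $g=-\mu\Delta u-\nabla\psi_\Lambda'(\dv u)+\xi$.

First, $\langle-\Delta u,u\cdot\nabla u\rangle=\int Q(\nabla u)$, where $Q(A):=AA^T:A-\frac12|A|^2\tr A$. Write $Ax=Dx+\omega\times x$ with $D$ symmetric. Then
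\[
Q(A)=\tr D^3-\tfrac12|D|^2\tr D-\omega\cdot D\omega,\qquad\det A=\det D+\omega\cdot D\omega.
\]
If $D$ has eigenvalues $a_i\ge0$, Schur's inequality $\sum a_i^3+3a_1a_2a_3\ge\sum_{i\ne j}a_i^2a_j$ gives $Q(A)+\frac32\det A\ge0$. Apply this to $\nabla u+KI$ where $|\nabla u|\ge K$, and use the trivial bound elsewhere. We get
\[
Q(\nabla u)+\tfrac32\det\nabla u\ge-CK|\nabla u|^2,\qquad\hbox{while}\quad\int\det\nabla u=0.
\]

The second term equals $\int\big(\psi_\Lambda'(\dv u)\tr((\nabla u)^2)-\psi_\Lambda(\dv u)\dv u\big)$. Its modulus is at most $C(K+\Lambda)\|\nabla u\|_2^2$, because $\dv u\ge-3K$.

For the third term let $hK<1$. Then ${\rm id}+hu$ has an inverse $Y$ with Lipschitz constant $(1-hK)^{-1}$. Hence $u^h:=u\circ Y=({\rm id}-Y)/h$ satisfies $K(u^h)\le K/(1-hK)$. Since $u\in W^{1,6}$, the quotient $(u^h-u)/h$ tends a.e.\ to $-u\cdot\nabla u$. It is dominated by $C\|u\|_\infty(\mathcal M+\mathcal M\circ Y)$, where $\mathcal M\in L^6$ is the maximal function of $|\nabla u|$. By the area formula, $\int(\mathcal M\circ Y)^2=\int\mathcal M^2\det(I+h\nabla u)$ is bounded. So the quotient converges weakly in $L^2$, and \eqref{g} gives $\langle\xi,u\cdot\nabla u\rangle\ge-\ep K^2$. This proves \eqref{key}.

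Now test \eqref{sys} with $\dot u$. Since $|P_t+\dv(Pu)|\le C|\dv u|$, we have
\[
\Big|\int\nabla P\cdot\dot u+\frac d{dt}\int P\dv u\Big|\le C\|\nabla u\|_2^2.
\]
Moreover $\int\partial_t(\kappa_nu)\cdot\dot u\ge-C\kappa_n\|u\|_\infty^2\|\nabla u\|_2^2-C\|u\|_2^2$. With \eqref{key}, \eqref{sup} and $K+\Lambda\le CZ$, we arrive at
\[
Z'\le C(Z+\kappa_nZ^2)\,Z.
\]
By \eqref{en} we have $\int Z\,dt\le C$. So, as long as $\kappa_nZ^2\le1$, we have $Z(t)\le CZ(s)$ for all $s\le t$, and therefore
\begin{equation}\label{Z}
Z(t)\le C_2\min\big(Z(0),1/t\big),
\end{equation}
with $C_2$ independent of $\kappa$ and $n$. Impose $4C_2^2\kappa(t)\le t^2$ and $4C_2^2Z(0)^2\delta_n\le1$. By continuity, \eqref{Z} then holds on the whole interval.

By \eqref{sup} and \eqref{Z}, $\int\|u\|_\infty^2$ is at most a number $B_n$ which does not depend on the interval. Stop the $m$-th Galerkin solution when $\int_0^t\|u\|_\infty^2$ reaches $B_n+1$. By \eqref{cond}, the stopped solutions are bounded in $L^4(L^\infty)$, so these integrals are equicontinuous in $t$. Along a subsequence they converge to the integral of a limit as above. Hence no stopping occurs for $m$ large. We can therefore choose $m(n)\to\infty$ such that the Galerkin solution with indices $(n,m(n))$ satisfies
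\[
\int_s^T\|u\|_\infty^2\,dt\le C/s+1\quad\hbox{for all }s>0.
\]

By \eqref{en}, each interval $(s/2,s)$ contains a time at which $Z\le C/s$. Thus \eqref{cond} and \eqref{second} bound this diagonal sequence away from $t=0$, independently of $\kappa$. A subsequence converges to a solution of \eqref{sys} which satisfies (i), \eqref{gap}, and \eqref{start} without the term $o(1)$. As $\bar u$ is arbitrary in \eqref{start}, we have $\rho u(t)\to\rho_0u_0$ in $L^1$ and $E(t)\to E_0$ as $t\to0$. Finally $\|\partial_t(\kappa u)\|_2\le\sqrt{\kappa(t)}\,C(t)$, with $C(t)$ locally bounded and independent of $\kappa$. Hence
\[
\theta:=\|\partial_t(\kappa u)\|_{L^\infty(0,T;L^2)}
\]
can be made arbitrarily small by the choice of $\kappa$.

\step{Fourth}{The work of $q$ is small.}
We show that $\iint q\dv u\le\ep/3$ if $\Lambda_0$ is large and then $\theta$ is small. In this step the constants do not depend on $\Lambda_0$ or $\kappa$.

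Take $\bar u$ with $\eta_1:=\int\rho_0|u_0-\bar u|^2$ small, and $h\in(0,1)$ with $h\|\nabla\bar u\|_\infty\le1$. Starting from a time $s>0$, which will tend to $0$, solve
\[
h\dot w=u-w,\quad w(s)=\bar u,\qquad\qquad hk'=K(1+hk)-k,\quad k(s)=\|\nabla\bar u\|_\infty.
\]
With $A=\nabla u$, $B=\nabla w$ and $F=I-hB$, we have
\begin{equation}\label{B}
A-B=h(\dot B+BA),\qquad\dot F=-FA+(I-F)/h.
\end{equation}
Since $Du\ge-KI$, the operator norm of $F$ is at most $1+hk\le2e^{\int K}$. This estimate, applied to mollifications of $u$, gives a Lipschitz solution $w$. It satisfies $K(w)\le k$, and $b:=h|B|\le C$ satisfies $\dot b\le C|A|-b/h$. Integrating the resulting inequalities for $b^2$ and $b^3$, we find
\[
\iint|B|^2\le C+C(\bar u)h,\qquad\iint\frac{b^3}{h^2}\le C\iint\frac{b^2|A|}h+C(\bar u)h^2.
\]
Use Young's inequality where $h|A|\le1$, and $b\le C$ elsewhere. This gives
\begin{equation}\label{Theta}
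\iint\frac{b^2|A|}h\le C\Theta(h)+C(\bar u)h^2,\qquad\Theta(h):=\iint\min\big(h|A|^3,|A|/h\big).
\end{equation}

If $\Lambda_0\ge C/h$ with $C$ large, then $\Lambda\ge2\|\dv w\|_\infty$, so that
\[
q\dv u\le2q\dv(u-w)\le2\nu|\dv(u-w)|^2.
\]
Test \eqref{sys} with $u-w$. By \eqref{g} and \eqref{B},
\begin{align*}
\langle\rho\dot u,u-w\rangle&\ge\frac12\frac d{dt}\int\rho|u-w|^2,\\
\langle-Lu+\nabla q,u-w\rangle&\ge\mu\|\nabla(u-w)\|_2^2+\frac h2\frac d{dt}\D(w)-C\int\frac{b^2|A|}h,\\
\langle\xi,u-w\rangle&\ge\ep(K-k)=\ep hk'-\ep hkK,\\
\langle\nabla P,u-w\rangle&\ge-h\frac d{dt}\int P\dv w-Ch\int|A||B|.
\end{align*}
Apply Gronwall's lemma to
\[
\frac12\int\rho|u-w|^2+\frac h2\D(w)+\ep hk-h\int P\dv w+Ch\ \ge\ \ep hk,
\]
and let $s\to0$. Using \eqref{start} and \eqref{Theta}, we obtain
\[
\iint q\dv u\le C\eta_1+C\Theta(h)+C(\bar u)h+C(\bar u,h)\,\theta.
\]
Now $\sum_j\Theta(2^{-j})\le C\iint|A|^2\le C$. Fix $\bar u$, and then a long finite range of small dyadic values of $h$. For at least one value in this range, the first three terms are small. Choose $\Lambda_0\ge C/h$ for the whole range, and finally $\theta$ small.

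\step{Fifth}{Conclusion.}
Testing \eqref{sys} with $u$ gives
\[
E(t)+\int_0^t\big(\D(u)+\ep K\big)=E_0+\int_0^t\!\!\int\big(q+P-p(\rho)\big)\dv u-\int_0^t\langle\partial_t(\kappa u),u\rangle,
\]
whence (ii). Moreover $f=-\nabla q-\xi-\partial_t(\kappa u)$. The field $\xi$ has zero mean by \eqref{g}, and $\langle\nabla q+\xi,\Phi\rangle\le3\int q+\ep\le4\ep$ for $\Phi\in\K$. This proves (iii).\qed

\bigskip\noindent{\bf Proof of Lemma~\ref{exist}.}
Apply Lemma~\ref{control} on $(0,T+1)$. Let $(\varphi_j)$ be a locally finite smooth partition of unity of $(0,T]$, whose supports tend to $0$ dyadically. For a function $g$, put $Sg:=\sum_j\varphi_j(t)\,g*\zeta_j$, where $\zeta_j\ge0$ is a space-time mollifier of radius $\ell_j$. Let $v:=Su$, and
\[
f_v:=\rho[v](\partial_tv+v\cdot\nabla v)-Lv+\nabla p(\sigma[v]).
\]
We have $K(v)\le SK(u)$. So, for small $\ell_j$, the field $v$ satisfies the hypothesis of \eqref{comp}, and $\int_0^TK(v)$ is bounded. By \eqref{dsig}, $\sigma[v]$ is bounded in $L^\infty(H^1)$. Also $\N(Sf)+|\int Sf|\le5\ep$, by convexity and translation invariance.

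Let $v\to u$ in $L^2(0,T;H^1)$ by decreasing the $\ell_j$. The following limits are uniform on each compact subinterval of $(0,T]$.
\begin{itemize}
\item $v\to u$ in $H^1\cap L^\infty$, while $\rho[v]\to\rho$ and $\sigma[v]\to\sigma$ in $L^2$.
\item $\rho[v](\partial_tv+v\cdot\nabla v)-S(\rho\dot u)\to0$ in $L^1$, because $\rho\in C([0,T+1];L^2)$ and $\partial_tu$ is locally bounded in $L^2$.
\item $\nabla p(\sigma[v])-S\nabla p(\sigma)$ is bounded in $L^2$ and tends to $0$ in $H^{-1}$. As $\K$ is precompact in $L^2$, the value of $\N$ on this difference tends to $0$.
\end{itemize}
Moreover $Lv=S(Lu)$. The errors on the $j$-th dyadic interval involve only the $\ell_i$ with $i\ge j-C$. Hence we can choose the $\ell_j$ so that these errors are uniformly small on $(0,T]$ and tend to $0$ with $t$. Then $\rho[v]v(t)\to\rho_0u_0$ in $L^1$, and $(\rho[v],v,\sigma[v])$ satisfies the bounds in (ii) and (iii) with $2\ep$ in place of $\ep$.

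Next, $\rho[v]$ is upper semicontinuous. Indeed, let $\phi\ge\rho_0$ be smooth and let $s>0$. Then $\rho[v](s)\le e^{3\int_0^sK(v)}\phi\circ Y_s$. The right-hand side is continuous, and its integral tends to $\int\phi$ as $s\to0$. Transport it to time $T$ by the smooth flow of $v$. We get continuous majorants of $\rho[v](T)$ whose masses approach $\int\rho_0$. So $\rho[v](T)$ is a.e.\ an infimum of continuous functions, and the flow carries this representative to all positive times.

Finally, $p(\sigma[v])$ is continuous. Choose a smooth $\bar p$ with $0<\bar p-p(\sigma[v])<\ep$; this changes $\N(f_v)$ by at most $C\ep$. After the change of frame of Remark~\ref{gal}, we have
\[
\N(f)+3G\le C\ep,\qquad E(t)+\int_0^t\D\le E_0+C\ep,
\]
with $C$ independent of $\ep$. Since $\min e>E_0$, condition \eqref{strict} holds for $\ep$ small.\qed

\bigskip\noindent{\bf Proof of Lemma~\ref{pert}.}
The proof is divided into five steps. Fix an integer $J\ge11/(9-8\gamma)$.

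\step{First}{Reduction to a smooth stress.}
Let $\delta$ be the infimum in \eqref{strict}, and take $a>0$ with $\int_a^Td\ge\frac12\int_0^Td$. Lowering $\bar p$ does not increase $\N(f)+3G$. Since $p(\rho)$ is upper semicontinuous, we may thus assume $3G\le\delta/8$ on $[a,T]$.

At a given time, mollify the measure of Lemma~\ref{mono}(ii) and add a positive multiple of $I$, so that the total trace becomes $d-3G-\delta/4$. The functions $f\in L^1$, $d$ and $G$ are continuous in time. Hence $[a,T]$ splits into finitely many intervals, on each of which a smooth positive definite $R(x)$ satisfies
\begin{equation}\label{R}
\langle f(t),\Phi\rangle\ge\int R:\nabla\Phi-\frac\delta{16}\quad\forall\Phi\in\K,\qquad
\frac{d(t)}2\le\int\tr R\le d(t)-3G(t)-\frac\delta8.
\end{equation}
We work on one of these intervals.

By Vitali's theorem, there are finitely many small disjoint ellipsoids $x_\alpha+A_\alpha B(0,2)$, with $A_\alpha=\delta_\alpha R(x_\alpha)^{1/2}$, which carry half of $\int\tr R$, and on which $R$ lies between $\frac12R(x_\alpha)$ and $2R(x_\alpha)$. In each of them we use the coordinate $y$ given by $x=x_\alpha+A_\alpha y$. If $\Psi$ is monotone, so is $\Psi^\alpha(y):=A_\alpha\Psi(x_\alpha+A_\alpha y)$, and $\dv\Psi^\alpha=A_\alpha^2:\nabla\Psi$. Put $e^\alpha:=c\,\delta_\alpha^{-2}\det A_\alpha$, with $c$ small and absolute. By Lemma~\ref{mono}(iii),
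\begin{equation}\label{packet}
\sum_\alpha e^\alpha o_{B(0,1)}(\Psi^\alpha)\le\int R:\nabla\Psi,\qquad
c'\int\tr R\le\sum_\alpha e^\alpha|A_\alpha|^2\le\int\tr R,
\end{equation}
with $c'>0$ absolute.

Let $N$ be a large integer. Cut the interval into windows of length $1/N$, and leave the remainder unchanged. In a window starting at $t_0$, let $X_t$ be the flow of $u$ with $X_{t_0}={\rm id}$. Thus $X_t={\rm id}+O(1/N)$ in $C^2$. We shall construct a smooth family of diffeomorphisms $Z_t$, with Eulerian velocity $w$, and a smooth function $\pi\ge0$. Near the ends of the window, $Z_t={\rm id}$ and $\pi=0$. The new triple is
\begin{equation}\label{new}
\rho':=(X_t\circ Z_t)_\#\rho(t_0),\qquad u':=u+(\nabla X_t\,w)\circ X_t^{-1},\qquad\bar p':=\bar p+\pi\circ X_t^{-1}.
\end{equation}
It solves the continuity equation and agrees with the old triple near the ends of each window. Moreover $\rho'$ is bounded and upper semicontinuous.

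Below, the symbols $\lesssim$ and $\asymp$ allow constants depending on everything fixed so far. They are uniform in $N$, in time and in the test field, and $o(1)$ refers to $N\to\infty$. We describe the construction in one ellipsoid, in the coordinate $y$, and drop the index $\alpha$.

\step{Second}{A tree of balls and its timetable.}
Let $\ell_j:=N^{-j}$. The ball of level $0$ is $B(0,1)$. A ball $B$ of level $j<J$ has $n\asymp N^3$ children. They have radius $\ell_{j+1}$, and their centers are the points in $B/10$ of a lattice of mesh $10\ell_{j+1}$ centered at the center of $B$.

Let $\tau_0:=N^{-18}$ and $\tau_{j+1}:=\tau_j/(8n)$, so that $\tau_j\asymp N^{-18-3j}$. Fill the middle third of the window with consecutive intervals of length $\tau_0$, called the periods of $B(0,1)$. Given a period of a ball of level $j<J$, divide its middle quarter into $2n$ intervals of length $\tau_{j+1}$. These are periods of its children, taken in the order $1,\dots,n,n,\dots,1$.

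For $B$ of level $j\ge1$, let $\chi_B(t)\in[0,1]$ be smooth, supported in the periods of $B$, and equal to $1$ on their middle halves, with a fixed symmetric profile. At level $0$ put $\chi_B=1$.

Each ball owns some \emph{particles}, which are balls of gas of mass exactly $M_j$. A ball of level $j<J$ owns $4n$ particles, one at each point $z'+\ell_{j+1}n_i$, where $z'$ is the center of a child. A ball $B$ of level $J$ owns eight particles in $B/5$, at the initial positions given by \eqref{fast}. A particle has initial radius $b\asymp M_j^{1/3}$, and will be compressed to radius $s_j$. We take
\[
M_j:=N^{-28-4j},\quad s_j:=N^{-20-4j}\quad(j<J),\qquad M_J:=N^{-38-4J},\quad s_J:=N^{-39-4J}.
\]

\step{Third}{Construction of $Z_t$ and $\pi$.}
To move a ball of radius $s$ along a path $z(t)$, we use the divergence free field
\[
{\rm curl}\Big[\tfrac12\,\zeta\big((y-z)/s\big)\,z'\times(y-z)\Big],
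\]
where $\zeta$ is a cut-off between $B(0,2)$ and $B(0,4)$. It translates $B(z,2s)$ rigidly. Its size, gradient and acceleration are at most $C|z'|$, $C|z'|/s$ and $C(|z'|^2/s+|z''|)$. When $z$ moves on a line and comes back, the flow returns to the identity.

\smallskip\noindent{\it (a) Distribution of the matter.}
Let $r_j:=N^{-7-4j/3}$. Since $\rho$ is bounded, averaging over the translates of a lattice proves the following. A ball of radius $r_j$ with mean density $\gtrsim1$ contains $\gtrsim N^4$ balls of radius $r_{j+1}$, with mean density $\gtrsim1$ and centers $100r_{j+1}$ apart. We call them bags. In the same way the torus contains many bags of radius $Cr_0$.

In a preliminary stage, we bring one bag to the center of each ellipsoid. At stage $j=0,\dots,J$, each ball of level $j$ has a bag of radius $r_j$ at its center. From it we send a bag of radius $r_{j+1}$ to the center of each child, and one to the position of each of its particles. Since $r_{j+1}^3\gg M_j$, a bag of the second kind contains a ball of mass $M_j$ and radius $\asymp M_j^{1/3}$. This ball is the particle. We shift the target by at most $r_{j+1}$, so that the particle is exactly centered.

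The bags of a stage move simultaneously, on segments, with the same time profile. Before the shifts, we match bags and targets so as to minimize the sum of the squared distances. Then the initial and final differences $\Delta_0,\Delta_1$ of two centers satisfy $\Delta_0\cdot\Delta_1\ge0$, and
\[
|(1-\vartheta)\Delta_0+\vartheta\Delta_1|\ge\min(|\Delta_0|,|\Delta_1|)/\sqrt2\qquad(0\le\vartheta\le1).
\]
So the moving fields have disjoint supports. Each stage lasts a time $\asymp1/N$, within the first quarter of the window. In the last quarter this motion is reversed.

\smallskip\noindent{\it (b) Compression.}
A particle centered at $0$ is brought to radius $s\in[s_j,b]$ by the radial diffeomorphism
\[
|y|^3\longmapsto|y|^3-(1-s^3/b^3)\,\beta(|y|^3).
\]
Here $\beta\ge0$ is smooth, $|\beta'|\le1$, $\beta(r)=r$ for $r\le b^3$, $\beta'\le0$ for $r\ge b^3+s_j^3$, and $\beta=0$ for $r\ge8b^3$. The density is multiplied by at most $(b/s)^3$ in $B(0,2s)$, and is not increased elsewhere. Suppose that the first two time derivatives of $\log s$ are $\lesssim1/\hat t$ and $\lesssim1/\hat t^{\,2}$. Direct differentiation gives
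\begin{equation}\label{rad}
|w|+|\nabla w|\lesssim\frac1{\hat t}\min\Big(1,\frac{s^3}{|y|^3}\Big),\qquad
\int\rho(t_0)\big(|\partial_t^2Z|+|\partial_tZ|^2\big)\lesssim\frac{M_js}{\hat t^{\,2}}.
\end{equation}
For a particle owned by a ball $B$ of level $j$, let $\hat t$ be $\tau_j$ plus the distance from $t$ to the periods of $B$. Outside the middle halves of these periods, we take
\begin{equation}\label{s}
s(t)\asymp\min\big(b,(N^{-4}\tau_j\hat t\,)^{1/3}\big),
\end{equation}
with the above bounds on the derivatives. We require $s=b$ for $\hat t\ge k_j\tau_j$, where $k_j\asymp N^{12+2j}$. Note that $k_j\tau_j\lesssim N^{-6}$, so compression does not overlap with (a). In the middle half of each period, $s$ decreases to $s_j$, stays equal to $s_j$ on the middle quarter, and comes back. There \eqref{rad} holds with $\hat t$ replaced by $\tau_j/\log N$.

\smallskip\noindent{\it (c) Motion of the particles.}
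This takes place in the middle quarters of the periods of the owner $B$. Let $e_j:=c_1^je^\alpha$, where $c_1$ is a small absolute constant.

If $B$ has level $j<J$, the four particles attached to a child $B'$ have the positions $z'+\ell_{j+1}(1+\vartheta_{B'}(t))n_i$. Starting from rest, we impose
\begin{equation}\label{park}
M_j\ell_{j+1}^2\,\vartheta_{B'}''=e_{j+1}\Big(\chi_{B'}-\frac1n\sum_{B''}\chi_{B''}\Big),
\end{equation}
the sum being over the children of $B$. The right-hand side is symmetric about the midpoint of the period and has zero mean on each half. So $\vartheta_{B'}$ comes back to rest at $0$. Moreover $|\vartheta_{B'}|\lesssim N^{-9}$, and the speeds are $\lesssim N^{8+2j}$.

If $B$ has level $J$, choose a unit vector $\omega$ with $|A\omega|^2\ge|A|^2/3$. Choose $z_1,\dots,z_4\in B/10$ on four lines parallel to $\omega$, at mutual distances $\gtrsim\ell_J$. The eight particles have the positions
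\begin{equation}\label{fast}
z_i\pm\frac{\ell_J}{100}\Big(2+\sin\big(\phi(t)+\tfrac{i\pi}2\big)\Big)\omega,\qquad i=1,\dots,4,
\end{equation}
where, in this formula only, $\pi$ is the usual number. The phase $\phi$ starts from $0$ and makes a whole number of turns. Its derivative is $\Omega$ times a cut-off of fixed profile, equal to $1$ on half of the middle quarter, where
\[
\tfrac12c_1e_J\le M_J\ell_J^2\Omega^2\le c_1e_J.
\]
Then $\Omega\tau_J\asymp N$, so $|\phi''|=o(\Omega^2)$, and the speeds are $\lesssim N^{19+2J}$.

Let $\mathcal E(t)$ be the kinetic energy, in the coordinate $x$, of the motions \eqref{fast} in all the ellipsoids. They run at full speed during a fraction of the time which depends only on $J$. By \eqref{packet} and \eqref{R}, for $c_1$ small and $N$ large,
\begin{equation}\label{gain}
4\mathcal E(t)\le d(t),\qquad\int_a^T\mathcal E\,dt\ge c_\gamma\int_0^Td\,dt,
\end{equation}
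with $c_\gamma>0$ depending only on $J$.

The operations (b), (c) on different particles have disjoint supports, and each is exactly undone. This defines $Z_t$.

We take for $\pi$ a sum of smooth bumps. Bumps of height $C$ cover the tubes swept in (a), the balls of radius $2b$ around the particles under compression, and the tubes swept in (c) during the current periods. Bumps of height $C(b/s)^{3\gamma}$ cover the balls of radius $2s$ around the compressed particles. Each bump is supported in a set of comparable dimensions in space and time. For $C$ large, $\bar p'>p(\rho')$.

\step{Fourth}{The negligible terms.}
Let $\Phi\in\K$ and $\tilde\Phi:=\nabla X_t^T\,\Phi\circ X_t$. For $\lambda:=1+C/N$, the field $\Psi:=\tilde\Phi+\lambda x$ is monotone and locally bounded, and $|D\Phi|\circ X_t\lesssim1+\dv\Psi$. Write $o_B:=o_B(\Psi^\alpha)$ and $d\varpi:=(1+\dv\Psi)\,dx$. The divergence theorem gives, for a ball $B_s$ of radius $s\le1$,
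\begin{equation}\label{mor}
\varpi(B_s)\lesssim s^2,\qquad\hbox{and}\qquad\varpi(B_s)\lesssim s^2\ell_j(1+o_B)\quad\hbox{if }B_s\subset B/4,\ B\hbox{ of level }j.
\end{equation}
The doubles of the children of $B$ are disjoint and lie in $B/5$. Hence, with an absolute constant,
\begin{equation}\label{child}
\frac1n\sum_{B'}\fint_{2B'}\dv\Psi^\alpha\le C\,o_B.
\end{equation}
By Lemma~\ref{mono}(iii) and induction, the mean of $1+o_B$ over the descendants at level $j$ of a ball of level $i$ is $\lesssim1/\ell_i$.

Let $\chi_j$ and $o_j$ denote $\chi_B$ and $o_B$ for the ball of level $j$ whose period contains $t$; they are zero if there is none. We claim that
\begin{equation}\label{neg1}
\int\big(\pi+|w|+|\nabla w|\big)\,d\varpi\lesssim N^{-1/8}\Big(1+\sum_\alpha\sum_{j\le J}\chi_jo_j\Big),\qquad
\int\pi\,dx\lesssim N^{-1/8},\qquad\|w\|_{H^1}=o(1).
\end{equation}
We also claim that the total inertial force $\int\rho(t_0)|\partial_t^2Z|$ is $o(1)$, apart from that of the particles in (c), and that the kinetic energy of $Z_t$ is $\mathcal E+o(1)$. The bound on $\int\pi\,dx$ is the first bound with $\Psi=0$. We check the others operation by operation.

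\smallskip\noindent{\it (a)} At stage $j$ there are $\lesssim N^{3j+3}$ bags of radius $r=r_{j+1}$, with speed $\lesssim N\ell_j$ and acceleration $\lesssim N^2\ell_j$. They contribute $\lesssim N^5r/\ell_j$ to $\|w\|_{H^1}^2$, and $\lesssim N^5r^2/\ell_j$ to the force and to the kinetic energy. The mean of $1+o_B$ over level $j$ is $\lesssim1$. So, by \eqref{mor}, they contribute $\lesssim N^4r/\ell_j$ to $\int(|w|+|\nabla w|)\,d\varpi$. Covering each tube by $\lesssim\ell_j/r$ balls of radius $\asymp r$, we find that the tubes have total $\varpi$-measure $\lesssim N^3r/\ell_j$. Since $r/\ell_j\le N^{-8}$, all these terms are $\lesssim N^{-3}$. The preliminary stage contributes $\lesssim N^2r_0=N^{-5}$.

\smallskip\noindent{\it (b)} Fix $j$, and consider the balls of level $j$ with $\hat t\asymp k\tau_j$, for a dyadic $k\lesssim k_j$. There are $\lesssim k$ of them. Each owns $\lesssim N^3$ particles, for which $s^3\lesssim N^{-4}k\tau_j^2$. By \eqref{rad}, they contribute
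\[
\lesssim N^3k\,\frac{s^3}{\hat t^{\,2}}\lesssim N^{-1}\ \hbox{ to }\|w\|_{H^1}^2,\qquad
\lesssim N^3k\,\frac{M_js}{\hat t^{\,2}}\lesssim N^{-7/3}\ \hbox{ to the force and the energy}.
\]
Let $i\in[0,j]$ be the least integer with $N^{3(j-i)}\le k$. These balls descend from $\lesssim kN^{-3(j-i)}$ balls of level $i$. Therefore $\ell_j\sum_B(1+o_B)\lesssim Nk^{2/3}$; if $i=0$, use that there is only one ancestor. By \eqref{rad} and \eqref{mor}, summed over dyadic shells, their contribution to $\int(|w|+|\nabla w|)\,d\varpi$ is
\[
\lesssim N^3\cdot Nk^{2/3}\,\frac{s^2}{\hat t}\lesssim N^{4/3}(k\tau_j)^{1/3}\lesssim N^{-2/3}.
\]
The sum over $k$ and the final compression cost only powers of $\log N$.

We turn to $\pi$. The quantity $(b/s)^{3\gamma}s^2$ increases with $b$ and decreases with $s$. So in the regime \eqref{s}, the first bound of \eqref{mor} gives a contribution
\[
\lesssim\sum_{k\ \rm dyadic}N^3k\,(k_j/k)^{\gamma-2/3}N^{-2(28+4j)/3}\lesssim N^3k_j\,N^{-2(28+4j)/3}\lesssim N^{-11/3}.
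\]
The same bound covers the balls of radius $2b$. In the middle half of a period we have $\chi_j=1$. There the second bound of \eqref{mor} gives, for each particle, a contribution
\[
\lesssim\Big(\frac{M_j}{s_j^3}\Big)^{\gamma-1}\frac{M_j}{s_j}\,\ell_j\,(1+o_j).
\]
Summed over the particles, the coefficient of $1+o_j$ is
\[
\lesssim N^{3+(\gamma-1)(32+8j)-8-j}\le N^{-1}\quad(j<J),\qquad
\lesssim N^{(\gamma-1)(79+8J)+1-J}\le N^{-1/8}\quad(j=J).
\]
The last inequality holds because $\gamma<9/8$ and $J(9-8\gamma)\ge11$.

\smallskip\noindent{\it (c)} At each level, the number of moving particles, times $s_j$, times the square of the bound on their speed, is $\lesssim N^{-1}$. By \eqref{mor}, this controls $\|w\|_{H^1}^2$, $\int(|w|+|\nabla w|)\,d\varpi$, and the $\varpi$-measure of the tubes. It also controls the kinetic energy of the surrounding gas, and the part $s_j^2|z'|^2$ of its inertial force. The remaining part of that force is $\lesssim N^3s_j^3/(M_j\ell_{j+1})=o(1)$. Finally, the particles governed by \eqref{park} have kinetic energy $\lesssim N^{-9}$. The claims are proved.

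\step{Fifth}{The main terms.}
Let $F$ be the inertial force of the particles in (c). For each particle, it is the mass measure times the acceleration in the coordinate $x$. We have
\[
\partial_t^2(X\circ Z)=\partial_t^2X+2\,\partial_t\nabla X\,\partial_tZ+\nabla^2X(\partial_tZ,\partial_tZ)+\nabla X\,\partial_t^2Z.
\]
The mass moved by $Z_t$ is $o(1)$, its kinetic energy is bounded, and $\nabla^2X=O(1/N)$. Hence
\[
\langle\rho'\dot u'-\rho\dot u,\Phi\rangle=\langle F,\tilde\Phi\rangle+o(1),
\]
where $\dot u'$ is the acceleration of the new flow. After an integration by parts, the changes in the viscous and pressure terms are bounded by \eqref{neg1}. Therefore
\begin{equation}\label{ff}
\langle f'-f,\Phi\rangle\ge\langle F,\Psi\rangle-\lambda\langle F,x\rangle-o(1)\Big(1+\sum_{\alpha,j}\chi_jo_j\Big).
\end{equation}

Consider the four particles attached to a child $B'$. By \eqref{park}, their contribution to $\langle F,\Psi\rangle$ is
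\[
e_{j+1}\Big(\chi_{B'}-\frac1n\sum_{B''}\chi_{B''}\Big)\quad\hbox{times an average of}\quad\frac1{\ell_{j+1}}\sum_in_i\cdot\Psi^\alpha(y_i),
\]
where $y_i$ ranges over the $i$-th particle. Up to a factor $1+o(1)$ and an error $\lesssim s_j/\ell_{j+1}^2=o(1)$, the last expression is the middle term of Lemma~\ref{mono}(iii). Using \eqref{child}, the particles of level $j<J$ thus contribute at least
\[
e_{j+1}\chi_{j+1}(c\,o_{j+1}-C\,o_j)-o(1).
\]
The forces in \eqref{fast} come in opposite pairs, directed along the line joining the two centers. They annihilate rigid motions, up to the finite size of the particles. The rigid motion which defines $o_J$ has gradient $\lesssim1/\ell_J$, and $s_J/\ell_J^2=o(1)$. So these forces contribute at least $-Cc_1e_J\chi_Jo_J-o(1)$.

The constants $c\le1$ and $C$ are absolute, and $\chi_{j+1}\le\chi_j$. Choose $Cc_1\le c/2$, sum over $j$ and $\alpha$, and use \eqref{packet}:
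\begin{equation}\label{tele}
\int R:\nabla\Psi+\langle F,\Psi\rangle\ge\frac c2\sum_{\alpha,j}e_j\chi_jo_j-o(1).
\end{equation}

We next compute $\langle F,x\rangle$. The right-hand sides of \eqref{park} add up to zero over the children, and the sum of their moduli is bounded. Since $\vartheta_{B'}=o(1)$, these particles contribute $o(1)$. In \eqref{fast}, the sum of $|x|^2$ over the eight centers does not depend on time. Differentiating it twice shows that these particles contribute $-2\mathcal E+o(1)$.

Finally, $\int R:\nabla\Phi=\int R:\nabla\Psi-\int\tr R+o(1)$, because $R$ is smooth. Combining \eqref{R}, \eqref{ff} and \eqref{tele}, we obtain for $N$ large
\[
\N(f')\le\int\tr R-2\mathcal E+\frac\delta{16}+o(1)\le d-2\mathcal E-3G-\frac\delta{16}+o(1).
\]

By \eqref{neg1} we have $G'=G+o(1)$ and $\|u'-u\|_{H^1}=o(1)$. Where $\rho'\ne\rho$, both $\rho^\gamma$ and $\rho'^\gamma$ are bounded by $\pi\circ X_t^{-1}$, and $\log\rho'\lesssim\log N$. Hence $\|\rho'-\rho\|_\gamma$ and $\|H(\rho')-H(\rho)\|_1$ are $o(1)$, also when $\gamma=1$. Since the moved mass is $o(1)$, the fourth step gives
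\[
\|\rho'u'-\rho u\|_1=o(1),\qquad E'=E+\mathcal E+o(1),\qquad\|\rho'u'\otimes u'-\rho u\otimes u\|_1\le2\mathcal E+o(1),
\]
where $E'$ is the new energy. Thus $d'=d-2\mathcal E+o(1)$, and \eqref{strict} holds for the new triple.

It remains to correct the mean of $f'$. If $\Phi$ is a constant vector, then $\tilde\Phi$ has Lipschitz constant $O(1/N)$. The force $F$ is made of groups with zero resultant, and the sum over the groups of force times diameter is bounded. Hence $\int f'=o(1)$ uniformly in time. The change of frame of Remark~\ref{gal} therefore alters all the above quantities by $o(1)$. Together with \eqref{gain}, this proves the lemma for $N$ large.\qed

\end{document}
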